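\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.08in]{geometry}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hm}{\mathcal H}\newcommand{\En}{\mathcal E}
\newcommand{\FA}{\mathcal A}\newcommand{\FB}{\mathcal B}
\newcommand{\II}{\mathrm{II}}\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diver}{div}\DeclareMathOperator{\Lip}{Lip}
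\newcommand{\proofstep}[2]{\par\smallskip\noindent Step~#1. \emph{#2}\ }
\title[Non-polyhedral minimizing cones in $\R^4$]
{Non-polyhedral minimizing cones in $\R^4$ for nearly equal surface tensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 49Q05; Secondary 49Q20, 53A10, 53C38}
\keywords{Minimal partitions, immiscible fluids, minimizing cones, triple junctions, Hopf differential, paired calibrations}

\begin{document}
\begin{abstract}
We determine the lowest dimension in which an energy-minimizing
partition into immiscible fluids can have a singularity that is not
polyhedral. It is four, and the surface tensions can be taken
arbitrarily close to one another. For every $\sigma>1$ sufficiently
close to $1$, we construct a minimizing partition of $\R^4$ into eight
cones, with tensions $1$ and $\sigma$, sixteen of whose faces are
curved. Thus Simons' flatness theorem has no polyhedral counterpart
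for general partitions above dimension three. The link of a curved face
is a minimal quadrilateral in $\Sph^3$. Its Hopf differential is real
along the junctions and is a nonzero constant in rectangular
coordinates. The sign of this constant gives the inequalities needed to
deform a strict calibration of the hypercube cone. The case of exactly
equal tensions in $\R^4$ remains open.
\end{abstract}
\maketitle

\section{Introduction}
A configuration of immiscible fluids in $\R^n$ is a finite partition
$\Omega=(\Omega_i)$ whose energy is a weighted sum of interface areas,
\begin{equation}\label{eq:energy}
 \En(\Omega;B)=\sum_{\{i,j\}}\sigma_{ij}\,
 \Hm^{n-1}(\partial^*\Omega_i\cap\partial^*\Omega_j\cap B).
\end{equation}
The positive constants $\sigma_{ij}$ are the surface tensions; see
White~\cite{White}. The singularities of minimizers are modelled on
minimizing cones. For two phases, Almgren~\cite{Almgren} in $\R^4$ and
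Simons~\cite{Simons} up to $\R^7$ proved that the interface of such a
cone is a hyperplane. Bombieri, De~Giorgi, and Giusti~\cite{BDG} showed
that this fails in $\R^8$.

With more phases, singular cones occur already in the plane. The
natural substitute for flatness is then that the cone be
\emph{polyhedral}, meaning that its interfaces lie in finitely many
hyperplanes. Minimizing cones in $\R^3$ are polyhedral for all
tensions, because their links are finite geodesic nets~\cite{AA}.
Taylor~\cite{Taylor} classified them for equal tensions. The
classification in higher dimensions is a long-standing problem;
see~\cite{SM}. Its first step is to decide in which dimension curved
faces begin to appear.

The low-dimensional minimizers in the literature are polyhedral. They
include the simplex cones of Lawlor and Morgan~\cite{LM}, the hypercube
cones of Brakke~\cite{Brakke}, and the products studied by Huang,
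Liang, and Zhang~\cite{HLZ}. The regularity theorem of Colombo, Edelen,
and Spolaor~\cite{CES} also concerns polyhedral cones. Flatness
theorems in the presence of junctions were proved by Wang~\cite{Wang}
for stable Plateau surfaces of quadratic area growth in $\R^3$, and by
Chodosh, Edelen, and Li~\cite{CEL} for minimizing capillary cones in
$\R^4$. The published non-polyhedral minimizers known to us, including
the capillary cones of Firester, Tsiamis, and Wang~\cite{FTW}, have
ambient dimension at least eight. Curved cones do occur in $\R^4$ for
two other problems. Morgan's example~\cite{Morgan} minimizes an
anisotropic area, and those of Wang and Zhang~\cite{WZ} are stable
branched immersions. Here area is Euclidean, and the competitors are
all partitions of locally finite perimeter.

\subsection{Curved minimizing cones}
Use the eight labels $\pm1,\dots,\pm4$, and put $e_{-i}=-e_i$ and
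$x_i=\ip{x}{e_i}$. The hypercube partition of $\R^4$ has the cells
\[
 Q_i=\{x:x_i>x_j\text{ for all }j\ne i\}.
\]
Divide the labels into the families $\FA=\{\pm1,\pm2\}$ and
$\FB=\{\pm3,\pm4\}$, and set
\begin{equation}\label{eq:tensions}
 \sigma_{ij}=
 \begin{cases}
 1,&\text{if $i$ and $j$ belong to the same family},\\
 \sigma,&\text{otherwise}.
 \end{cases}
\end{equation}
For $1\le\sigma<2$ these tensions satisfy the strict triangle
inequalities. Minimality is understood as in
Definition~\ref{def:min}.

\begin{theorem}\label{thm:main}
There are $\sigma_0>1$ and $C>0$ with the following property. For each
$\sigma\in(1,\sigma_0)$ there is a positively $1$-homogeneous
bi-Lipschitz map $\Theta:\R^4\to\R^4$, with
$\Lip(\Theta-\mathrm{id})\le C(\sigma-1)$, such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item The partition into the cones $\Omega_i=\Theta(Q_i)$ is strictly
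minimizing for the tensions \eqref{eq:tensions}.
\item The sixteen faces between cells of different families are
congruent minimal hypersurfaces, whose second fundamental form has rank
two at every interior point. The other eight faces are flat.
\end{enumerate}
In particular, this minimizing cone is not polyhedral.
\end{theorem}

\begin{corollary}\label{cor:product}
Let $n\ge4$ and $\delta>0$. There are tensions in $[1,1+\delta]$ and a
minimizing partition of $\R^n$ whose tangent cone is non-polyhedral at
every point of an $(n-4)$-dimensional subspace.
\end{corollary}

In view of the three-dimensional result recalled above, the ambient
dimension in Theorem~\ref{thm:main} cannot be lowered.

\subsection{The Hopf differential of a four-sided face}
One of the curved faces lies in the chamber
\[
 K=\{x\in\R^4:|x_2|\le x_1,\ |x_4|\le x_3\},
\]
and the others are obtained from it by reflections. Its normal obeys
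four inequalities, each of which becomes the junction balance condition
on one wall of $K$.

\begin{theorem}\label{thm:face}
For $\sigma>1$ sufficiently close to $1$, there is a minimal conical
hypersurface $M\subset K$, $C^1$-close to $K\cap\{x_1=x_3\}$, whose
second fundamental form has rank two at every interior point. Its unit
normal $\nu$, chosen close to $(e_1-e_3)/\sqrt2$, satisfies
\begin{equation}\label{eq:normal-ineq}
 \sqrt2\,\sigma(\nu_1\mp\nu_2)\ge1,\qquad
 \sqrt2\,\sigma(\nu_3\mp\nu_4)\le-1
\end{equation}
throughout $M$. Equality holds in the first inequality on the wall
$x_1=\pm x_2$, and in the second on the wall $x_3=\pm x_4$.
\end{theorem}

The proof adapts the method of Matinpour~\cite{Matinpour}, who studies
free boundary minimal $Y$-surfaces face by face. There the junction
conditions are turned into boundary conditions for a holomorphic Hopf
differential, which is reflected and controlled at the corners to give
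information on signs. The faces in~\cite{Matinpour} have two corners,
and a differential that is real along both edges must vanish.
Choe~\cite{Choe} obtains umbilicity in the same way with up to three
corners. Our face has four corners, so exactly one real differential
survives. It has no zeros, and its sign yields
\eqref{eq:normal-ineq}. Four-sided minimal disks bounded by curvature
lines are classical; see Smyth~\cite{Smyth} and Karcher, Pinkall, and
Sterling~\cite{KPS}. What is new here is their use to verify a
calibration inequality.

\subsection{A strict calibration of the hypercube cone}
The second ingredient is a quantitative form of Brakke's
theorem~\cite{Brakke}. For $x\ne0$, write
\begin{equation}\label{eq:alpha}
 \|x\|=\max_i x_i,\qquad z=\frac{x}{\|x\|},\qquad
 \alpha_i=1-z_i\in[0,2],\qquad D_{ij}=\alpha_i+\alpha_j.
\end{equation}
If $j\ne\pm i$, then $D_{ij}$ vanishes exactly on the common face of
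$Q_i$ and $Q_j$.

\begin{theorem}\label{thm:cube}
There are bounded divergence-free vector fields $F_i$ on $\R^4$, with
$F_i=e_i$ on $Q_i$, such that almost everywhere
\[
 |F_i-F_j|^2\le2-c_0D_{ij}^2\quad(j\ne\pm i),\qquad
 |F_i-F_{-i}|\le\frac75,\qquad c_0=\frac6{625}.
\]
\end{theorem}

Paired calibrations are due to Lawlor and Morgan~\cite{LM} and to
Brakke~\cite{Brakke}. The idea of shortening a constant field away from
its cell comes from~\cite{Brakke}, and is related to Lawlor's vanishing
calibrations~\cite{Lawlor}. We need the quadratic margin in
Theorem~\ref{thm:cube}, so we give explicit fields and a full proof.

\subsection{Scope and organization}
Theorem~\ref{thm:main} settles the question of the first curved
dimension for general tensions, and also for tensions in any prescribed
neighborhood of equal ones. It does not settle it for exactly equal
tensions. At $\sigma=1$ our cone is the polyhedral hypercube cone. We
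give no numerical value for $\sigma_0$.

Section~\ref{sec:setting} fixes the setting and records the calibration
principle. Section~\ref{sec:cube} proves Theorem~\ref{thm:cube}.
Sections~\ref{sec:face} and~\ref{sec:hopf} construct the curved face
and prove Theorem~\ref{thm:face}. Section~\ref{sec:flux} extends its
normal to a divergence-free field, and Section~\ref{sec:proof} proves
minimality. Section~\ref{sec:question} states the remaining question.
The appendix treats the linear problem at the corners.

\section{Partitions, calibrations, and notation}\label{sec:setting}

\subsection{Minimizing partitions}
A partition of $\R^n$ is a finite family of sets of locally finite
perimeter that are disjoint and cover $\R^n$ up to null sets. Put
$\Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$, and let
$\nu_{ij}$ be the unit normal pointing into $\Omega_i$. Then
\begin{equation}\label{eq:structure}
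 D\mathbf 1_{\Omega_i}=\sum_{j\ne i}\nu_{ij}\,\Hm^{n-1}|_{\Sigma_{ij}};
\end{equation}
see~\cite[Chapter~29]{Maggi}.

\begin{definition}\label{def:min}
A partition $\Omega$ is minimizing if
$\En(\Omega;B)\le\En(\Omega';B)$ for every open ball $B$ and every
partition $\Omega'$, with the same labels, that agrees with $\Omega$
outside a compact subset of $B$. It is strictly minimizing if equality
implies $\Omega'=\Omega$ up to null sets.
\end{definition}

Divergences are understood in the sense of distributions. The factor
$\sqrt2$ in the next lemma is a normalization.

\begin{lemma}\label{lem:calibration}
Let $\Omega$ be a partition of $\R^n$, and let $V_i$ be bounded
divergence-free vector fields. Suppose that, for all $i\ne j$:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $|V_i-V_j|\le\sqrt2\,\sigma_{ij}$ almost everywhere.
\item At $\Hm^{n-1}$-almost every point of $\Sigma_{ij}$, the field
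$V_i-V_j$ has essential limit $\sqrt2\,\sigma_{ij}\nu_{ij}$.
\end{enumerate}
Then $\Omega$ is minimizing. It is strictly minimizing if, in addition,
the cells are open, connected, and unbounded, and \textup{(i)} holds
with a locally uniform positive margin inside every cell.
\end{lemma}
\begin{proof}
The mollifications $V_i^\delta$ are smooth, are divergence-free, and
satisfy (i). For a competitor $\Omega'$, the function
$\mathbf 1_{\Omega_i}-\mathbf 1_{\Omega_i'}$ has compact support in
$B$. Its derivative therefore pairs to zero with $V_i^\delta$. Summing
over $i$ and using \eqref{eq:structure} gives
\[
 \sum_{\{i,j\}}\int_{\Sigma_{ij}\cap B}\ip{V_i^\delta-V_j^\delta}{\nu_{ij}}
 =\sum_{\{i,j\}}\int_{\Sigma'_{ij}\cap B}\ip{V_i^\delta-V_j^\delta}{\nu'_{ij}}
 \le\sqrt2\,\En(\Omega';B).
\]
By (ii) and dominated convergence, the left side tends to
$\sqrt2\,\En(\Omega;B)$.

Under the additional hypotheses, the margin passes to the mollified
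fields. Equality then forces $\Hm^{n-1}(\Sigma'_{ij}\cap\Omega_k)=0$
for all $i,j,k$. Each $\mathbf 1_{\Omega_i'}$ is thus constant on each
$\Omega_k$, and the constant is determined outside $B$.
\end{proof}

\subsection{Transport of vector fields}
Let $\Theta$ be an orientation-preserving bi-Lipschitz homeomorphism of
$\R^4$. The Piola transform of a bounded field $U$ is defined almost
everywhere by
\begin{equation}\label{eq:piola}
 (\Theta_\#U)(\Theta(x))=\frac{D\Theta(x)\,U(x)}{\det D\Theta(x)}.
\end{equation}
For a test function $\phi$, a change of variables gives
$\int\ip{\Theta_\#U}{\nabla\phi}=\int\ip{U}{\nabla(\phi\circ\Theta)}$.
Hence $\Theta_\#U$ is divergence-free whenever $U$ is.

\subsection{Symmetries and coordinates}
Let $G$ be the group generated by the signed permutations of
$(x_1,x_2)$ and those of $(x_3,x_4)$. It acts on the labels and
preserves both families. The sixteen images of $K$ tile $\R^4$, and the
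stabilizer of $K$ is generated by the sign changes of $x_2$ and $x_4$.
With $S=[-1,1]^2$, the points of $K$ with $x_1,x_3>0$ have coordinates
\begin{equation}\label{eq:coords}
 x=u\bigl(1,\ \xi,\ 1+t,\ (1+t)\eta\bigr),\qquad
 u>0,\quad t>-1,\quad(\xi,\eta)\in S.
\end{equation}
The volume element is $u^3(1+t)\,du\,dt\,d\xi\,d\eta$. The walls of $K$
are $\xi=\pm1$ and $\eta=\pm1$, and the common face of $Q_1$ and $Q_3$
is $t=0$.

We write $\eps=\sigma-1$. Constants denoted by $C$ or implied by
$O(\cdot)$ are independent of the point and of small $\eps>0$.

\section{Proof of the strict calibration inequality}\label{sec:cube}
Fix $\kappa=6/25$, and define on $[0,2]$
\[
 g(a)=\kappa\Bigl(a-\frac{a^2}4\Bigr),\qquad
 f(a)=1-\kappa\Bigl(\frac{3a^2}2-\frac{a^3}4\Bigr).
\]
These polynomials satisfy
\begin{equation}\label{eq:fg}
 f'=-3g,\qquad f(a)=1-a\,g(a)-\frac\kappa2a^2,\qquad
 0\le g\le\kappa,\qquad f(2)=\frac1{25}.
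\end{equation}
With the notation \eqref{eq:alpha}, set
\begin{equation}\label{eq:F}
 F_i=
 \begin{cases}
 f(\alpha_i)\,e_i-g(\alpha_i)\,z&\text{outside }Q_{-i},\\
 f(2)\,e_i&\text{in }Q_{-i}.
 \end{cases}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
\proofstep{1}{Check the divergence.}
On $Q_i$ we have $\alpha_i=0$ and $F_i=e_i$. The field is also constant
on $Q_{-i}$. On $Q_k$ with $k\ne\pm i$, we have $z=x/x_k$ and
$\alpha_i=1-x_i/x_k$. Since $\diver z=3/x_k$ and $\alpha_i$ is constant
along rays,
\[
 \diver F_i=-\frac{f'(\alpha_i)}{x_k}-\frac{3g(\alpha_i)}{x_k}=0.
\]
Away from the origin, $F_i$ is discontinuous only across
$\partial Q_{-i}$. Its jump there is radial, hence tangent to that
boundary. Thus $F_i$ is divergence-free.

\proofstep{2}{Estimate adjacent labels.}
Let $j\ne\pm i$, and suppose first that $x\notin Q_{-i}\cup Q_{-j}$.
Put
\[
 \begin{gathered}
 a=\alpha_i,\qquad b=\alpha_j,\qquad \gamma=g(a)-g(b),\\
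 P_a=\frac\kappa2a^2+a\,g(b),\qquad P_b=\frac\kappa2b^2+b\,g(a).
 \end{gathered}
\]
Then $F_i-F_j=f(a)e_i-f(b)e_j-\gamma z$. By \eqref{eq:fg}, its
components along $e_i$ and $-e_j$ are $1-\gamma-P_a$ and
$1+\gamma-P_b$. The other two components have absolute value at most
$|\gamma|$. Therefore
\begin{equation}\label{eq:pair}
 |F_i-F_j|^2\le2-2(P_a+P_b)+\tfrac12(P_a+P_b)^2
 +\tfrac12(P_a-P_b)^2+2\gamma(P_a-P_b)+4\gamma^2.
\end{equation}
Write $w=a+b\in[0,4]$, $q=ab\ge0$, and $v=1-w/4\in[0,1]$. Direct
substitution gives
\[
 P_a+P_b=\kappa\Bigl(\frac{w^2}2+qv\Bigr),\qquad
 P_a-P_b=\kappa(a-b)\Bigl(\frac w2+\frac q4\Bigr),\qquad
 \gamma=\kappa(a-b)v.
\]
Since $(a-b)^2=w^2-4q$, the right side of \eqref{eq:pair} equals
$2-\kappa(w^2+2qv)+\kappa^2R$, where
\[
 \begin{split}
 R&=\frac12\Bigl(\frac{w^2}2+qv\Bigr)^2
 +(w^2-4q)\Bigl(4-w+\frac{w^2}8+\frac q2+\frac{q^2}{32}\Bigr)\\
 &=w^2(4-wv)-qv\Bigl(16-\frac{w^2}2\Bigr)
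 -q^2\Bigl(2-\frac{v^2}2-\frac{w^2}{32}\Bigr)-\frac{q^3}8.
 \end{split}
\]
Each subtracted term is nonnegative, so $R\le4w^2$. It follows that
\[
 |F_i-F_j|^2\le2-\kappa(1-4\kappa)w^2=2-c_0D_{ij}^2.
\]

If $x\in Q_{-i}$, then $F_i-F_j=f(2)e_i-f(b)e_j+g(b)z$ and $z_i=-1$.
Its component along $-e_j$ is $1-g(b)-\kappa b^2/2\in[0,1]$. The other
three components have absolute value at most $\kappa$. Hence
$|F_i-F_j|^2\le1+3\kappa^2<2-16c_0$, which suffices because
$D_{ij}\le4$. The case $x\in Q_{-j}$ is symmetric.

\proofstep{3}{Estimate opposite labels.}
On $Q_i\cup Q_{-i}$ we have $|F_i-F_{-i}|=26/25$. Elsewhere put
$s=z_i$, so that $\alpha_{\pm i}=1\mp s$. Then
\[
 F_i-F_{-i}=\Bigl(2-\frac{5\kappa}2-\frac{3\kappa}2s^2\Bigr)e_i+\kappa s\,z.
\]
Since $|s|\le1$,
\[
 |F_i-F_{-i}|^2\le\Bigl(\frac75-\frac3{25}s^2\Bigr)^2+3\kappa^2s^2
 =\frac{49}{25}-\frac{102}{625}s^2+\frac9{625}s^4\le\frac{49}{25}.
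 \qedhere
\]
\end{proof}

\section{Construction of the curved face}\label{sec:face}
For a positive function $h\in C^1(S)$, let
\[
 M_h=\{u(1,\xi,h,h\eta):u>0,\ (\xi,\eta)\in S\},\qquad
 \Sigma_h=M_h\cap\Sph^3.
\]
The cone $M_h$ lies in $K$, and its four sides lie in the four walls.
Its unit normal $\nu$ is the positive multiple of
\begin{equation}\label{eq:normal}
 \Bigl(h-\xi h_\xi,\ h_\xi,\ -1-\frac{\eta h_\eta}h,\ \frac{h_\eta}h\Bigr).
\end{equation}
The cone is minimal in $\R^4$ exactly when $\Sigma_h$ is minimal in
$\Sph^3$. We impose the junction conditions
\begin{equation}\label{eq:bc}
 \sqrt2\,\sigma(\nu_1\mp\nu_2)=1\quad\text{on }\xi=\pm1,\qquad
 \sqrt2\,\sigma(\nu_3\mp\nu_4)=-1\quad\text{on }\eta=\pm1.
\end{equation}
They express the balance between two curved faces of tension $\sigma$,
which are mirror images in a wall, and one flat face of tension $1$
lying in that wall.

For $h=1$, the link is a totally geodesic square $\Sigma_0$ with
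constant normal $\nu^0=(e_1-e_3)/\sqrt2$. It satisfies \eqref{eq:bc}
with $\sigma=1$.

\begin{proposition}\label{prop:existence}
For all small $\eps=\sigma-1>0$, there is $h\in W^{2,4}(S)$ such that
$\Sigma_h$ is minimal, \eqref{eq:bc} holds, and
\begin{equation}\label{eq:small}
 \|h-1\|_{C^1(S)}+\|h-1\|_{W^{2,4}(S)}\le C\eps.
\end{equation}
The function $h$ is even in $\xi$ and in $\eta$, and is smooth on $S$
away from the four vertices.
\end{proposition}
\begin{proof}
Recall that $W^{2,4}(S)\subset C^{1,1/2}(S)$ and that $W^{1,4}(S)$ is a
Banach algebra. The mean curvature of $\Sigma_h$ is affine in $D^2h$,
with coefficients depending smoothly on $(\xi,\eta,h,Dh)$. Together
with the four residuals in \eqref{eq:bc}, it defines a $C^1$ map
\[
 W^{2,4}(S)\times\R\longrightarrow
 L^4(S)\times\prod_{\text{sides }I}W^{3/4,4}(I)
\]
near $(h,\sigma)=(1,1)$. This map vanishes at $(1,1)$.

A variation $\dot h$ moves $\Sigma_0$ with normal velocity
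\[
 w=-\frac{\dot h}{\sqrt2\,(2+\xi^2+\eta^2)^{1/2}}.
\]
Because $\Sigma_0$ is totally geodesic, the tangential velocity changes
neither the mean curvature nor the normal to first order. The mean
curvature varies by $(\Delta+2)w$, up to a fixed nonzero factor. The
normal varies by $-\nabla w-wX$, where $X$ is the position vector.

Let $d$ be a constant normal to one of the walls. Along the
corresponding side, $d$ is perpendicular to $X$ and to the tangent of
that side. Its tangential part is therefore a nonzero constant multiple
of the conormal $n$. The variation of $\ip{\nu}{d}$ is thus a nonzero
constant multiple of $\partial_nw$.

The differential in $h$ is consequently equivalent to the Neumann
problem for $\Delta+2$ on $\Sigma_0$. It is an isomorphism by
Proposition~\ref{prop:neumann}. The implicit function theorem gives a
locally unique solution, of class $C^1$ in $\sigma$, and hence
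\eqref{eq:small}. The problem is invariant under the sign changes of
$x_2$ and $x_4$, so uniqueness gives evenness. Smoothness in the
interior and up to the open sides follows from Schauder theory for
smooth quasilinear equations with a conormal boundary condition,
starting from $h\in C^{1,1/2}$; see~\cite{Lieberman}.
\end{proof}

From now on $h$ is this solution, and we write $M=M_h$ and
$\Sigma=\Sigma_h$. No bound on the curvature at the vertices will be
needed.

\section{Holomorphic boundary identities and the sign of the normal}\label{sec:hopf}
The metric of $\Sigma$ is bi-Lipschitz equivalent to that of $S$ and is
smooth away from the vertices. By the uniformization of quadrilaterals,
there is a conformal homeomorphism from a closed Euclidean rectangle
onto $\Sigma$ that takes vertices to vertices. It is a smooth
diffeomorphism away from them. Let $\zeta=a+ib$ be the coordinate on
the rectangle, chosen so that its horizontal sides correspond to
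$\eta=\pm1$. The Hopf differential is $\varphi\,d\zeta^2$, where
\[
 \varphi=\II(\partial_a,\partial_a)-\II(\partial_b,\partial_b)
 -2i\,\II(\partial_a,\partial_b).
\]
It is holomorphic because $\Sigma$ is minimal in $\Sph^3$.

\begin{lemma}\label{lem:hopf}
The function $\varphi$ is a nonzero real constant. Consequently, away
from the vertices, the shape operator $d\nu$ has an eigenvalue $k$ in
the horizontal direction and the eigenvalue $-k$ in the vertical
direction, where $k$ is either everywhere positive or everywhere
negative.
\end{lemma}
\begin{proof}
\proofstep{1}{The differential is real on the sides.}
Let $T$ be tangent to an open side, and let $d$ be normal to the wall
containing it. By \eqref{eq:bc}, $\ip{\nu}{d}$ is constant along the
side, so $\ip{d\nu(T)}{d}=0$. The tangential part of $d$ is a nonzero
multiple of the conormal. Hence $T$ is a principal direction, and
$\varphi$ is real on the side.

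\proofstep{2}{Reflect and remove the vertices.}
Schwarz reflection extends $\varphi$ to a doubly periodic function,
holomorphic outside the lattice formed by the reflected vertices. The
reflections in two adjacent sides compose to a half-turn. The extension
is therefore even about every lattice point.

The integral of $|\varphi|$ over the rectangle is a constant multiple
of $\int_\Sigma|\II|\,dA$, which is finite by \eqref{eq:small}. An
integrable holomorphic function on a punctured disk has at most a
simple pole, and evenness excludes such a pole. Thus $\varphi$ is
entire and doubly periodic. It is therefore constant, and the constant
is real.

\proofstep{3}{The constant is not zero.}
If $\varphi=0$, then $\nu$ is constant. The four conditions
\eqref{eq:bc} give $\nu=(e_1-e_3)/(\sqrt2\,\sigma)$. This is not a unit
vector, since $\sigma\ne1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:face}]
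Proposition~\ref{prop:existence} and Lemma~\ref{lem:hopf} give all
assertions except \eqref{eq:normal-ineq}. Put
\[
 d=e_1-e_2,\qquad \psi=\sqrt2\,\sigma\ip{\nu}{d}-1.
\]
The function $\psi$ is continuous on the closed quadrilateral and
vanishes on the side $\xi=1$. Away from the vertices,
\begin{equation}\label{eq:dpsi}
 \nabla\psi=\sqrt2\,\sigma\,d\nu(d^\top),
\end{equation}
where $d^\top$ is the projection of $d$ to $T\Sigma$.

\proofstep{1}{Two transversality properties.}
Let $T$ be the unit tangent to the curves $\eta=\text{const}$, pointing
towards increasing $\xi$. On $\Sigma_0$ it is a positive multiple of
$e_2-\xi Y/|Y|^2$, where $Y=(1,\xi,1,\eta)$. The inner product of this
vector with $d$ is $-(2+\xi+\eta^2)/|Y|^2\le-1/4$. By
\eqref{eq:small}, for small $\eps$,
\begin{equation}\label{eq:Td}
 \ip{T}{d}<0\qquad\text{on all of }\Sigma.
\end{equation}
On the side $\xi=-1$, the inward conormal $n$ is a positive multiple of
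$d'-\ip{d'}{\nu}\nu$, where $d'=e_1+e_2$. Since $d'\perp d$ and $\nu$
is close to $\nu^0$,
\begin{equation}\label{eq:nd}
 \ip{n}{d}<0\qquad\text{on }\xi=-1.
\end{equation}

\proofstep{2}{Locate the extremum.}
Suppose that $k>0$. The operator $d\nu$ is invertible and $d^\top\ne0$
by \eqref{eq:Td}. Hence $\psi$ has no interior critical point. On the
open side $\xi=-1$, the conormal is horizontal. Equations
\eqref{eq:dpsi} and \eqref{eq:nd} give
\[
 \partial_n\psi=\sqrt2\,\sigma k\ip{n}{d}<0,
\]
so the minimum of $\psi$ is not attained there. On the sides
$\eta=\pm1$, the vector $T$ is horizontal, and
\[
 \partial_T\psi=\sqrt2\,\sigma k\ip{T}{d}<0.
\]
By continuity, $\psi$ decreases strictly along each of these closed
sides towards $\xi=1$. Its minimum over $\Sigma$ is therefore attained
on $\xi=1$, and $\psi\ge0$. If $k<0$, the same argument applies to
$-\psi$. Using also the evenness of $h$, we obtain in both cases
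\begin{equation}\label{eq:signA}
 k\bigl(\sqrt2\,\sigma(\nu_1\mp\nu_2)-1\bigr)\ge0.
\end{equation}

\proofstep{3}{Exchange the two families.}
Let $\iota(x)=(x_3,x_4,x_1,x_2)$. The surface $\iota\Sigma$ corresponds
to the function $1/h(\eta,\xi)$ and has normal $-\iota\nu$. It is
minimal, satisfies \eqref{eq:bc}, and is $C^1$-close to $\Sigma_0$. The
exchange interchanges the horizontal and vertical directions and
reverses the normal. The horizontal principal curvature of
$\iota\Sigma$ is therefore again $k$. Step~2 gives
\begin{equation}\label{eq:signB}
 k\bigl(-\sqrt2\,\sigma(\nu_3\mp\nu_4)-1\bigr)\ge0.
\end{equation}

\proofstep{4}{Determine the sign.}
At $(\xi,\eta)=(0,0)$, evenness and \eqref{eq:normal} give
$\nu_2=\nu_4=0$. If $k<0$, then \eqref{eq:signA} and \eqref{eq:signB}
imply
\[
 0<\sqrt2\,\sigma\nu_1\le1,\qquad 0<-\sqrt2\,\sigma\nu_3\le1
\]
at that point. This gives $|\nu|^2\le\sigma^{-2}<1$, a contradiction.
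Thus $k>0$, and \eqref{eq:normal-ineq} follows.
\end{proof}

\section{Extension of the normal field}\label{sec:flux}

\subsection{The deformed partition}
Fix a smooth function $\chi(t)$ that equals one for $|t|\le1/3$ and has
support in $|t|<1/2$. In the coordinates \eqref{eq:coords}, define
\[
 H=1+\chi(t)\bigl(h(\xi,\eta)-1\bigr)\qquad\text{on }K,
\]
with $H=1$ where $x_1x_3=0$. Since $h$ is even, $H$ extends to a
continuous $G$-invariant function on $\R^4\setminus\{0\}$. Set
\[
 \Theta(x)=(x_1,x_2,Hx_3,Hx_4),\qquad \Theta(0)=0,\qquad
 \Omega_i=\Theta(Q_i).
\]
On the support of $\chi$, the gradients of $t$, $\xi$, and $\eta$ are
$O(1/|x|)$. By \eqref{eq:small},
\begin{equation}\label{eq:DTheta}
 \Lip(\Theta-\mathrm{id})\le C\eps.
\end{equation}
For small $\eps$, the map $\Theta$ is therefore a bi-Lipschitz
homeomorphism. It is $G$-equivariant and $1$-homogeneous, and it
preserves each chamber.

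If $i$ and $j$ belong to the same family, $\Theta$ preserves the
hyperplane $x_i=x_j$. For $j\ne-i$, the face $\Sigma_{ij}$ is then flat
and has normal $(e_i-e_j)/\sqrt2$. The face $\Sigma_{13}$ is $M$, with
$\nu_{13}=\nu$, and the other mixed faces are its images under $G$.
Opposite cells meet only at the origin.

\subsection{A divergence-free correction}
On $M$, viewed as a function of $(\xi,\eta)$, define
\[
 Z^0=\sqrt2\,\sigma\nu-(e_1-e_3).
\]
By \eqref{eq:small}, $Z^0=O(\eps)$. The conditions \eqref{eq:bc} say
that $Z^0$ is tangent to each wall along the corresponding side.
Theorem~\ref{thm:face} says that
\begin{equation}\label{eq:Z0sign}
 Z^0_1\mp Z^0_2\ge0,\qquad Z^0_3\mp Z^0_4\le0.
\end{equation}

\begin{lemma}\label{lem:Z}
There is a $G$-equivariant divergence-free field $Z$ on $\R^4$ with
$|Z|\le C\eps$ and the following properties. At the points $\Theta(x)$,
where $x$ is interior to $K$ and $|t|<1/3$, the field is smooth and
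\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $Z=Z^0(\xi,\eta)+O(\eps|t|)$;
\item $|e_1-e_3+Z|^2=2\sigma^2+O(\eps t^2)$;
\item $Z_1\mp Z_2\ge0$ and $Z_3\mp Z_4\le C\eps|t|(1\mp\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\proofstep{1}{Define the field.}
For $|t|\le1/3$ we have $\Theta(x)=u(1,\xi,h(1+t),h(1+t)\eta)$ and
$\det D\Theta=h^2$. The images under $D\Theta$ of $\partial_u$,
$u^{-1}\partial_t$, $u^{-1}\partial_\xi$, and $u^{-1}\partial_\eta$ are
\begin{equation}\label{eq:frame}
 \begin{aligned}
 E_u&=\bigl(1,\ \xi,\ (1+t)h,\ (1+t)\eta h\bigr),&
 E_t&=\bigl(0,\ 0,\ h,\ \eta h\bigr),\\
 E_\xi&=\bigl(0,\ 1,\ (1+t)h_\xi,\ (1+t)\eta h_\xi\bigr),&
 E_\eta&=(1+t)\bigl(0,\ 0,\ h_\eta,\ h+\eta h_\eta\bigr).
 \end{aligned}
\end{equation}
They form a uniformly nondegenerate frame. At $t=0$, expand
\[
 h^2Z^0=p^uE_u+p^tE_t+p^\xi E_\xi+p^\eta E_\eta.
\]
The four coefficients are $O(\eps)$, continuous on $S$, and smooth in
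its interior. Tangency to the walls gives
\begin{equation}\label{eq:pwall}
 p^\xi=0\quad\text{on }\xi=\pm1,\qquad
 p^\eta=0\quad\text{on }\eta=\pm1.
\end{equation}
In the interior of $S$, put
$p^*=-3p^u-\partial_\xi p^\xi-\partial_\eta p^\eta$. Define
\[
 \begin{aligned}
 P^u&=\chi p^u-\tfrac13\chi'\,(p^t+tp^*),& P^t&=\chi\,(p^t+tp^*),\\
 P^\xi&=\chi p^\xi,& P^\eta&=\chi p^\eta,
 \end{aligned}
\]
and, in the interior of $K$,
\[
 Z^\flat=\frac1{1+t}\Bigl(P^u\partial_u
 +\frac1u\bigl(P^t\partial_t+P^\xi\partial_\xi+P^\eta\partial_\eta\bigr)\Bigr).
\]
This field is smooth there, and
\[
 u(1+t)\diver Z^\flat
 =3P^u+\partial_tP^t+\partial_\xi P^\xi+\partial_\eta P^\eta=0.
\]
Let $Z=\Theta_\#Z^\flat$. For $|t|\le1/3$,
\begin{equation}\label{eq:Zformula}
 Z=\frac{p^uE_u+(p^t+tp^*)E_t+p^\xi E_\xi+p^\eta E_\eta}{h^2(1+t)}.
\end{equation}
In particular, $Z=Z^0$ on $M$.

\proofstep{2}{Use minimality to bound $p^*$.}
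Near an interior point of $M$, the field $N=e_1-e_3+Z$ is smooth and
divergence-free, and it equals $\sqrt2\,\sigma\nu$ on $M$. Since $M$ is
minimal, $\diver_MN=0$. Hence
\[
 \ip{D_\nu N}{\nu}=\diver N-\diver_MN=0.
\]
For $T$ tangent to $M$, we also have $\ip{D_TN}{\nu}=0$, because $|N|$
is constant on $M$. It follows that
\begin{equation}\label{eq:firstorder}
 \ip{\partial_tZ}{\nu}=0\qquad\text{at }t=0.
\end{equation}
The vectors \eqref{eq:frame} are affine in $t$ with bounded
coefficients. Differentiating \eqref{eq:Zformula} therefore gives
\[
 \partial_tZ|_{t=0}=h^{-2}p^*E_t+O(\eps).
\]
Since $\ip{E_t}{\nu}=-1/\sqrt2+O(\eps)$, equation
\eqref{eq:firstorder} shows that $p^*=O(\eps)$ uniformly in the
interior of $S$. In particular, $|Z^\flat|+|Z|\le C\eps$.

\proofstep{3}{Extend across the walls.}
Apply the divergence theorem, with a test function, on the part of $K$
where $|\xi|,|\eta|\le1-\delta$. By \eqref{eq:pwall} and the continuity
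of $p^\xi$ and $p^\eta$, the boundary flux tends to zero with $\delta$.
Thus the extension of $Z^\flat$ by zero outside $K$ is divergence-free.
By evenness of $h$, it is equivariant under the stabilizer of $K$.
Adding its sixteen images defines a bounded, equivariant,
divergence-free field $Z^\flat$ on $\R^4$. The same properties hold for
$Z=\Theta_\#Z^\flat$.

\proofstep{4}{Verify the estimates.}
Formula \eqref{eq:Zformula} now gives
\[
 Z=Z^0+tZ'+O(\eps t^2),\qquad Z'=O(\eps),\qquad \ip{Z'}{\nu}=0.
\]
This proves (i) and (ii). For (iii), subtract components in
\eqref{eq:frame} and \eqref{eq:Zformula} to obtain
\[
 \begin{aligned}
 Z_1\mp Z_2&=\frac{Z^0_1\mp Z^0_2}{1+t},\\
 Z_3\mp Z_4&=Z^0_3\mp Z^0_4
 +\frac{1\mp\eta}h\Bigl(\frac{p^t+tp^*}{1+t}-p^t\Bigr).
 \end{aligned}
\]
The last parenthesis is $O(\eps|t|)$, so \eqref{eq:Z0sign} gives (iii).
\end{proof}

\section{Proof of minimality}\label{sec:proof}
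With $F_i$ as in \eqref{eq:F}, put $U_i=F_i-e_i$ and define
\begin{equation}\label{eq:V}
 V_i=
 \begin{cases}
 e_i+\Theta_\#U_i+Z,&i\in\FA,\\
 e_i+\Theta_\#U_i,&i\in\FB.
 \end{cases}
\end{equation}
These fields are bounded and divergence-free. The family $(V_i)$ is
equivariant under $G$.

\begin{proposition}\label{prop:calibration}
For all small $\eps>0$ and almost every $x$, the following inequalities
hold at $y=\Theta(x)$:
\[
 |V_i-V_j|^2\le2\sigma_{ij}^2-\frac{c_0}2D_{ij}(x)^2\quad(j\ne\pm i),
 \qquad |V_i-V_{-i}|\le\frac{141}{100}<\sqrt2.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:piola}, \eqref{eq:DTheta}, and Lemma~\ref{lem:Z},
$V_i(y)=F_i(x)+O(\eps)$. Theorem~\ref{thm:cube} therefore proves the
assertion for opposite labels. It also proves it for $j\ne\pm i$
whenever $D:=D_{ij}(x)\ge1/4$.

Assume from now on that $D<1/4$. By homogeneity and symmetry, we may
take $\|x\|=1$ and $x$ interior to $K$. If the labels belong to
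different families, order them so that $i\in\FA$. Put $m=e_i-e_j$, and
write
\[
 V_i-V_j=N+W,\qquad W=\Theta_\#(U_i-U_j).
\]
Here $N=m$ within a family, and $N=m+Z$ for different families. Note
that $x_i,x_j\in[1-D,1]$, so $|\ip{m}{x}|\le D$.

\proofstep{1}{Estimate $N$.}
We claim that
\begin{equation}\label{eq:Nest}
 |N|^2\le2\sigma_{ij}^2+C\eps D^2,\qquad
 \ip{N}{y}=\ip{m}{x}+O(\eps D).
\end{equation}
Within a family, $|N|^2=2$, and $\ip{m}{y}$ is either $\ip{m}{x}$ or
$H\ip{m}{x}$. The claim is then immediate.

For different families, positivity of $x_i$ and $x_j$ gives
$i\in\{1,\pm2\}$ and $j\in\{3,\pm4\}$. Since $x\in K$, we also have
$x_1,x_3\in[1-D,1]$. Hence $|t|\le4D/3<1/3$. If $j=\pm4$, then
\[
 1\mp\eta=\frac{x_3-x_j}{x_3}\le\frac{4D}3.
\]
Expanding the squares gives
\[
 |N|^2=|e_1-e_3+Z|^2-2\ip{Z}{e_1-e_i}+2\ip{Z}{e_3-e_j}.
\]
Lemma~\ref{lem:Z}(ii) and (iii) now prove the first assertion of
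\eqref{eq:Nest}.

The normal $\nu$ is perpendicular to $(1,\xi,h,h\eta)$. The inner
product of $Z^0$ with this vector is therefore $h-1$. By
Lemma~\ref{lem:Z}(i), $\ip{Z}{y}=(h-1)x_1+O(\eps|t|)$. Since $y_i=x_i$
and $y_j=hx_j$, we find
\[
 \ip{N}{y}=x_i-x_j+(h-1)(x_1-x_j)+O(\eps D).
\]
This proves the second assertion, because $|x_1-x_j|\le D$.

\proofstep{2}{Estimate $W$.}
Formula \eqref{eq:F} gives
\[
 U_i-U_j=-\gamma x+R,\qquad \gamma=O(D),\qquad R=O(D^2),
\]
where $\gamma=g(\alpha_i)-g(\alpha_j)$ and
$R=(f(\alpha_i)-1)e_i-(f(\alpha_j)-1)e_j$. Homogeneity gives
$D\Theta(x)x=y$. With $J=\det D\Theta(x)=1+O(\eps)$, it follows that
\[
 W=-\frac\gamma J\,y+R+O(\eps D^2).
\]
In particular, $W=U_i-U_j+O(\eps D)$, and so
\begin{equation}\label{eq:W2}
 |W|^2=|U_i-U_j|^2+O(\eps D^2).
\end{equation}
Using $N=m+O(\eps)$, $|\ip{m}{x}|\le D$, and \eqref{eq:Nest}, we also
obtain
\begin{equation}\label{eq:NW}
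 \ip{N}{W}=-\gamma\ip{m}{x}+\ip{m}{R}+O(\eps D^2)
 =\ip{m}{U_i-U_j}+O(\eps D^2).
\end{equation}

\proofstep{3}{Absorb the errors.}
Since $F_i-F_j=m+U_i-U_j$ and $|m|^2=2$, equations
\eqref{eq:Nest}--\eqref{eq:NW} and Theorem~\ref{thm:cube} give
\[
 |N+W|^2\le2\sigma_{ij}^2+\bigl(|F_i-F_j|^2-2\bigr)+C\eps D^2
 \le2\sigma_{ij}^2-(c_0-C\eps)D^2.
\]
The proposition follows for $C\eps\le c_0/2$.
\end{proof}

\begin{remark}
The Hopf differential enters through the term $\ip{Z}{e_1-e_i}$ in
Step~1 and its counterpart for $j$. Near a junction, the available
margin is quadratic in the distance to that junction. These two terms
need not vanish to second order, so their smallness alone would not
suffice. Theorem~\ref{thm:face} gives them the favorable sign. For
$\sigma<1$ the sign is reversed, and we make no claim of minimality in
that range.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
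Assertion (ii) and the properties of $\Theta$ were established in
Sections~\ref{sec:hopf} and~\ref{sec:flux}. For (i), we apply
Lemma~\ref{lem:calibration} to the fields \eqref{eq:V}.
Proposition~\ref{prop:calibration} gives the required upper bounds.

At a relative interior point of $\Sigma_{ij}$, the continuous function
$D_{ij}\circ\Theta^{-1}$ vanishes. The field
$\Theta_\#(U_i-U_j)=O(D_{ij})$ therefore has essential limit zero. On a
flat face, the limit of $V_i-V_j$ is $e_i-e_j=\sqrt2\,\nu_{ij}$. On $M$
it is $e_1-e_3+Z^0=\sqrt2\,\sigma\nu$, and equivariance gives the other
curved faces. Thus the partition is minimizing.

The cells are open, connected, and unbounded. Inside a cell $Q_k$, only
$\alpha_k$ vanishes, so every $D_{ij}$ is positive. The margin in
Proposition~\ref{prop:calibration} is therefore locally uniform in each
$\Omega_k$, and minimality is strict.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
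Choose $1<\sigma<\min\{\sigma_0,1+\delta\}$ and take the cells
$\Omega_i\times\R^{n-4}$. The fields $(V_i,0)$, independent of the
additional variables, satisfy conditions (i) and (ii) of
Lemma~\ref{lem:calibration}. The product partition is therefore
minimizing. It is its own tangent cone at every point of
$\{0\}\times\R^{n-4}$.
\end{proof}

\section{The remaining question}\label{sec:question}
Step~3 in the proof of Lemma~\ref{lem:hopf} shows the source of the
curvature. The four junction conditions determine a constant normal,
and that vector has unit length only when $\sigma=1$. The flatness of
the hypercube cone thus depends on an exact relation among the
tensions, while its minimality survives when that relation is broken.

\begin{question}
Is there a non-polyhedral minimizing cone in $\R^4$ when all surface
tensions are equal?
\end{question}

Theorem~\ref{thm:main} does not decide this. It does show that a
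negative answer cannot be obtained by an argument that remains valid
under small changes of the tensions.

\appendix
\section{The Neumann problem on the spherical square}\label{app:corners}
The square $\Sigma_0$ has geodesic sides. Each of its four angles is
$\omega=\arccos(-1/3)$, so
\begin{equation}\label{eq:angle}
 \frac\pi\omega>\frac32.
\end{equation}
Indeed, the unit inward normals $(e_1-e_2)/\sqrt2$ and
$(e_3-e_4)/\sqrt2$ of two adjacent walls are perpendicular, and their
components along $\nu^0$ are $1/2$ and $-1/2$. Their projections to
$T\Sigma_0$ at the common vertex make an angle with cosine $1/3$. The
inequality holds because $\omega<2\pi/3$.

We use the following classical result; see
Grisvard~\cite[Sections~1.5.2 and~4.4]{Grisvard}. Let $\Gamma$ be a
plane sector of opening $\omega<\pi$, and let $p>2$ satisfy
$2-2/p<\pi/\omega$. Suppose that $w\in H^1(\Gamma)$ has bounded support
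and is a weak solution of a Neumann problem with $\Delta w\in L^p$ and
with boundary datum in $W^{1-1/p,p}$ on each side. Then
$w\in W^{2,p}(\Gamma)$. The two data need not satisfy a compatibility
condition at the vertex, since the two normals are linearly
independent.

\begin{proposition}\label{prop:neumann}
The map
\[
 W^{2,4}(\Sigma_0)\longrightarrow
 L^4(\Sigma_0)\times\prod_{\text{sides }I}W^{3/4,4}(I),\qquad
 w\longmapsto\bigl((\Delta+2)w,\ (\partial_nw|_I)_I\bigr),
\]
is an isomorphism.
\end{proposition}
\begin{proof}
\proofstep{1}{Exclude the eigenvalue two.}
The coordinates $s=(\xi,\eta)/\sqrt2$ are gnomonic coordinates on
$\Sigma_0$. They range over a Euclidean square of side $\sqrt2$, on
which $|s|\le1$. In these coordinates,
\[
 dA=(1+|s|^2)^{-3/2}\,ds\le ds,\qquad
 |\nabla w|^2\,dA\ge(1+|s|^2)^{-1/2}|Dw|^2\,ds\ge\frac{|Dw|^2}{\sqrt2}\,ds.
\]
The first positive Neumann eigenvalue of the Euclidean square is
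$\pi^2/2$. Hence
\[
 \min_{c\in\R}\int_{\Sigma_0}(w-c)^2\,dA
 \le\frac{2\sqrt2}{\pi^2}\int_{\Sigma_0}|\nabla w|^2\,dA.
\]
Every positive Neumann eigenvalue of $\Sigma_0$ is thus at least
$\pi^2/(2\sqrt2)>2$. By the Fredholm alternative, the problem has a
unique weak solution $w\in H^1(\Sigma_0)$ for all data in the stated
space.

\proofstep{2}{Prove regularity at the vertices.}
The solution belongs to $L^4$. It is of class $W^{2,4}$ away from the
vertices, by the usual interior and boundary estimates. At a vertex,
use stereographic projection from its antipode in the great sphere
containing $\Sigma_0$. The two geodesic sides become straight rays
meeting at the angle $\omega$. The equation becomes a Neumann problem
for the Euclidean Laplacian, with data multiplied by smooth factors.

Multiply $w$ by a radial cutoff equal to one near the vertex. The new
terms are supported away from the vertex and belong to $L^4$. By
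\eqref{eq:angle}, the result quoted above applies with $p=4$. Thus
$w\in W^{2,4}(\Sigma_0)$. The map in the statement is bounded and
bijective, so it is an isomorphism.
\end{proof}

\end{document}
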